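# Non-degenerate fractional noise restores uniqueness for reflected rough differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normally reflected differential equation driven by fractional Brownian motion almost surely has a unique solution, provided the noise acts in every normal direction at the boundary. This holds in every dimension, for every Hurst parameter, and in the non-smooth domains of the classical Itô theory. It confirms the non-degeneracy conjecture of Gassiat, who showed that uniqueness can fail for $H<1/2$. For Brownian motion we remove the non-degeneracy assumption. We also show that regularity of the driver alone does not suffice: in a convex cone, uniqueness can fail for an elliptic equation whose driver is Hölder continuous of every order below one.

## 1. Introduction

Let $B$ be an $m$-dimensional fractional Brownian motion (fBm) on $[0,1]$ with Hurst parameter $H\in(0,1)$. Let $D\subset\mathbb R^d$ be the closure of a connected open set. We study
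$$dX_t=b(X_t)\,dt+\sigma(X_t)\,d\mathbf B_t+dK_t,\qquad X_t\in D, \tag{1.1}$$
where $K$ has bounded variation and pushes along inward normals when $X\in\partial D$.

Here $\mathbf B$ is any weakly geometric $\alpha$-Hölder rough path above $B$, with $H/2<\alpha<H$, and $b,\sigma\in C_b^{\lfloor1/\alpha\rfloor+2}$. This covers Young integration for $H>1/2$, the canonical lift [CQ] for $H>1/4$, and non-canonical lifts [LV] for every $H$.

For $x\in\partial D$, let $\mathcal N(x)$ be the set of unit vectors $\nu$ such that, for some $r>0$, the open ball with centre $x-r\nu$ and radius $r$ misses $D$. Put $\mathcal N(x)=\emptyset$ for $x\notin\partial D$. We use the two standard conditions of [LS, Sa] and one condition on $\sigma$.

**(A)** There is $r_0>0$ such that, for all $x\in\partial D$, the set $\mathcal N(x)$ is nonempty and $\nu\cdot(y-x)\ge-|y-x|^2/(2r_0)$ for all $\nu\in\mathcal N(x)$, $y\in D$.

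**(B)** There are $r_1,c_1>0$ such that each $x\in\partial D$ has a unit vector $l_x$ with $l_x\cdot\nu\ge c_1$ whenever $\nu\in\mathcal N(y)$ and $|y-x|<r_1$.

**(ND)** $\sigma(x)^\top\nu\ne0$ for all $x\in\partial D$ and $\nu\in\mathcal N(x)$.

Every convex domain satisfies (A). Convex polyhedra, bounded convex domains and bounded $C^2$ domains satisfy (A) and (B). Ellipticity on $\partial D$ implies (ND). In a smooth domain, (ND) only asks that at each boundary point some noise field is transversal.

### Previous results

- For Brownian motion, there is a unique *adapted* solution under (A) and (B), by Tanaka, Lions–Sznitman and Saisho [Ta, LS, Sa].
- For rough drivers with $\alpha>1/3$, Aida [A1, A2] proved existence under (A) and (B).
- For $d=1$ and $\alpha>1/3$, uniqueness is due to Deya, Gubinelli, Hofmanová and Tindel [DGHT]. See also [ALP].
- For $\alpha>1/2$, Falkowski and Słomiński [FS] proved uniqueness in orthants and boxes. For smooth domains, see the introduction of [G]. Castaing, Marie and Raynaud de Fitte [CMR] left uniqueness in general convex sets open.
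- For $H<1/2$, Gassiat [G, Theorem 2.5] found an affine equation in a half-plane that almost surely has infinitely many solutions.

Gassiat conjectured that some non-degeneracy of the vector fields restores uniqueness for fBm [G, Remark 2.7(2)]. Aida [A2] also asks for a non-trivial class of reflected rough equations with uniqueness. To my knowledge, no uniqueness theorem for a general class of multiplicative noises was known when $d\ge2$ and $H<1/2$.

### New results

**Theorem 1.** For every $H\in(0,1)$ and $m\ge1$ there is an event $\Omega_0$ of probability one, depending only on the path $B$, on which the following holds for all $\mathbf B,D,b,\sigma$ as above that satisfy (A) and (ND).

1. For every $a\in[0,1)$ and $x\in D$, equation (1.1) has at most one solution on $[a,1]$ with $X_a=x$.
2. If (B) holds, it has exactly one, denoted $X^{a,x}$. For each $R$ there are path-dependent constants $C,\vartheta>0$ such that, for $|x|,|y|\le R$ and small $h$,
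$$\|X^{a,x}-X^{a,y}\|_\infty\le C|x-y|^\vartheta,\qquad \|X^{a,x}-X^{a,x,h}\|_\infty\le Ch^\vartheta .$$
Here $X^{a,x,h}$ is the projection scheme of Section 2. In particular, the solution is adapted if the lift is.
3. If (B) holds and weakly geometric rough paths $\mathbf B^j$ converge to $\mathbf B$ in the $\alpha$-Hölder metric, then any solutions driven by $\mathbf B^j$ and started from $(a,x)$ converge uniformly to $X^{a,x}$.

In Gassiat's example, (ND) fails at exactly one point, so it cannot be omitted for $H<1/2$. It can be omitted for $H=1/2$.

**Theorem 2.** Let $\mathbf B$ be the Stratonovich lift of Brownian motion, let $b,\sigma\in C_b^\infty$, and assume (A) and (B). Almost surely, for all $(a,x)$, equation (1.1) has exactly one solution, with no adaptedness required.

Theorem 2 is the almost sure Brownian case of [G, Remark 2.7(1)]. We do not prove the deterministic statement suggested there.

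The last result answers the uniqueness question for Young equations in convex sets negatively.

**Theorem 3.** There are a circular cone $D\subset\mathbb R^3$, a uniformly elliptic $\sigma\in C_b^\infty$, and a deterministic driver that is $\alpha$-Hölder for every $\alpha<1$, such that the reflected Young equation has two solutions with the same initial point.

### Method

The starting point is the viability theorem of Ciotir and Răşcanu [CR]. They express the property of staying in a closed set as a pathwise *contingency condition*: the point $x+\sigma(x)(B_t-B_\tau)$ lies in the set up to a higher-order remainder. They then build approximate solutions in the set and show that these are Cauchy.

We include the reflection measure in the remainder, and read contingency at a contact time $\tau$ as a restriction on the noise. It says that $\tau$ almost minimises a projection of $B$, unless $K$ moves nearby. Section 3 deduces that the total oscillation of $B$ near the contact times is, on average over scales, at most a constant times the variation $k$ of the reflection terms. Down to scale $\varepsilon$, errors are therefore amplified by at most $\varepsilon^{-\lambda k}$. For small $k$ this is beaten by the error $\varepsilon^\alpha$ made at the last scale.

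## 2. Solutions and approximate solutions

Write $f_{st}=f_t-f_s$ and $\operatorname{osc}_If=\sup_{s,t\in I}|f_{st}|$. Let $|K|$ be the variation measure of $K$. Set
$$\gamma=\min(2\alpha,1)>H.$$
Constants $C$ may depend on $\mathbf B,D,b,\sigma$, but not on the solutions or time intervals considered.

Let $\varphi_{st}$ be the flow of the unreflected equation. We use the following standard facts [FV, Chapters 10–11]. The flow is jointly continuous, is $C^1$ in space, and depends continuously on the rough path, locally uniformly in space. The Euler estimates for the equation and its linearisation give, for all $s\le t$ and $x,y\in\mathbb R^d$,
$$|\varphi_{st}(x)-x-\sigma(x)B_{st}|\le C(t-s)^\gamma, \tag{2.1}$$
$$|\varphi_{st}(x)-\varphi_{st}(y)-(x-y)|\le C\big(|B_{st}|+(t-s)^\gamma\big)|x-y|\le C_*(t-s)^\alpha|x-y|. \tag{2.2}$$
The constants are uniform over bounded sets of rough paths.

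A **solution** on $[a,T]\subset[0,1]$ is a continuous pair $(X,K)$, with $X$ in $D$, $K$ of bounded variation and $K_a=0$, such that
$$dK_t=\nu_t\,d|K|_t,\qquad \nu_t\in\mathcal N(X_t)\quad\text{for $|K|$-a.e. }t, \tag{2.3}$$
and, as the mesh of the partition $\mathcal P$ of $[a,T]$ tends to zero,
$$\sum_{[u,v]\in\mathcal P}|X_v-\varphi_{uv}(X_u)-K_{uv}|\longrightarrow0. \tag{2.4}$$
By (2.4), $X$ determines $K$. Over a partition of $[s,t]$ we have
$$X_t-\varphi_{st}(X_s)=\sum_{[u,v]}\big[\varphi_{vt}(X_v)-\varphi_{vt}(\varphi_{uv}(X_u))\big].$$
Hence (2.2) and (2.4) give
$$|X_t-\varphi_{st}(X_s)-K_{st}|\le C_*(t-s)^\alpha\,|K|(s,t]. \tag{2.5}$$
Conversely, (2.5) implies (2.4).

This is the usual notion of solution, in which $X$ solves the rough equation driven by the joint lift of $(t,\mathbf B,K)$ [A1]. Indeed, in the Euler expansion of that equation on $[u,v]$, the terms without $K$ form the expansion of $\varphi_{uv}$. The terms with $K$, other than $K_{uv}$, are $o(1)|K|(u,v]$. This gives (2.4). In the other direction, (2.5) gives the Euler expansion with a remainder bounded by a power greater than one of a control.

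For $0\le\delta\le1$, a **$\delta$-solution** is a càdlàg pair $(X,K)$, with $K$ of bounded variation and $K_a=0$, that satisfies (2.3), (2.5) and
$$\operatorname{dist}(X_t,D)\le\delta,\qquad |\Delta K_t|\le\delta\qquad\text{for all }t.$$
By (2.5), $\Delta X=\Delta K$. The $0$-solutions are exactly the solutions.

The **projection scheme** $X^{a,x,h}$ starts from $x$ and follows $\varphi$ between the times $a+jh$. At each of these times it jumps to a nearest point of $D$, chosen measurably. Let $K$ be the sum of the jumps. Then (2.3) holds by the definition of $\mathcal N$, and (2.5) follows by telescoping over the jumps. Thus, for small $h$, the scheme is a $\delta$-solution with $\delta=Ch^\alpha$.

We will use two elementary inequalities. By (A),
$$\nu\cdot(y-x)\ge-C(\delta+|y-x|^2)\qquad\text{if }\nu\in\mathcal N(x),\ \operatorname{dist}(y,D)\le\delta\le1. \tag{2.6}$$
For càdlàg $V$ of bounded variation,
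$$|V_t|^2\le|V_s|^2+2\int_{(s,t]}V_u\cdot dV_u. \tag{2.7}$$

## 3. The contact estimate

This section concerns only the path $B$. Fix an integer $L$ with
$$L^{-H}\le1/16,\qquad L^{H-1}\le1/4.$$
Let $\varepsilon_n=L^{-n}$, and let $\mathcal D_n$ be the family of closed intervals $[j\varepsilon_n,(j+1)\varepsilon_n]\subset[0,1]$. Each has $L$ children in $\mathcal D_{n+1}$.

**Theorem 4.** There are a constant $\Lambda=\Lambda(H,m)$ and an event $\Omega_0$ of probability one on which, for all $\gamma>H$ and $C_0<\infty$, there is $\Gamma<\infty$ with the following property.

Let $E\subset[a,T]\subset[0,1]$ and $N\ge0$. Let $\mu$ be a finite measure on $[a,T]$, of mass $\|\mu\|$. Suppose there are unit vectors $v_\tau\in\mathbb R^m$, $\tau\in E$, such that
$$v_\tau\cdot(B_t-B_\tau)\ge-\mu(I)-C_0|I|^\gamma \tag{3.1}$$
whenever $I\in\mathcal D_n$, $n\le N$, $I\subset[a,T]$, $\tau\in E\cap I$ and $t\in I$. Then
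$$\sum_{n=0}^N\ \sum_{I\in\mathcal D_n,\ I\cap E\ne\emptyset}\big(|I|^H+\operatorname{osc}_IB\big)\le\Lambda\|\mu\|N+\Gamma. \tag{3.2}$$

The model case is the record set of scalar fBm, which has Hausdorff dimension $H$ [BCSW]. We need a bound without logarithmic loss that holds for all $E$ and $\mu$ simultaneously. We obtain it by a Peierls-type count of trees.

### 3.1 Two Gaussian estimates

A point is a *$\kappa$-minimiser* of a function if its value is within $\kappa$ of the minimum. For a unit vector $v$, call $I$ **$(v,\kappa)$-bad** if the restriction of $v\cdot B$ to $I$ has two $\kappa|I|^H$-minimisers at distance at least $|I|/L$.

**Lemma 5.** There is $c_H$ such that, for every deterministic $S\subset\mathcal D_n$,
$$\mathbb P\big(\text{every }I\in S\text{ is }(v,\kappa)\text{-bad}\big)\le(c_H\kappa L^2)^{|S|}.$$

*Proof.* We begin with a deterministic fact, in the spirit of the isolation lemma of Mulmuley, Vazirani and Vazirani. Given $f\in C[0,1]$, let $\mathcal U$ be the closed set of $u\in\mathbb R$ for which $f(t)+ut$ has two $\kappa$-minimisers with $t_2(u)-t_1(u)\ge1/L$. We claim that
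$$\operatorname{Leb}(\mathcal U)\le16\kappa L^2. \tag{3.3}$$

If $t,t'$ are $\kappa$-minimisers for $u<u'$ respectively, adding the two defining inequalities gives $(u'-u)(t'-t)\le2\kappa$. So if $u,u'\in\mathcal U$ and $u'-u\ge4\kappa L$, then
$$t_2(u')\le t_1(u)+\frac1{2L}\le t_2(u)-\frac1{2L}.$$
A $4\kappa L$-separated subset of $\mathcal U$ therefore has at most $2L$ points. The $4\kappa L$-neighbourhood of a maximal such subset covers $\mathcal U$, which proves (3.3).

By scaling, we may take the intervals to be $[j,j+1]$, $j\in S$, for a scalar fBm $\beta$. We use the spectral representation $\beta_t=W(\widehat{\mathbf 1}_{[0,t]})$. Here $W$ is isonormal on the real Hilbert space of functions satisfying $F(-\xi)=\overline{F(\xi)}$, with inner product
$$\langle F_1,F_2\rangle=c\int F_1\overline{F_2}\,|\xi|^{1-2H}d\xi,\qquad c=c(H).$$
Put $g_j=(2\pi c)^{-1}|\xi|^{2H-1}\widehat{\mathbf 1}_{[j,j+1]}$. These functions are linearly independent. They have a common norm, which is finite because $0<H<1$. By Plancherel's theorem,
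$$\mathbb E[\beta_tW(g_j)]=h_j(t):=\operatorname{Leb}([0,t]\cap[j,j+1]).$$

Let $G$ be the Gram matrix of $(g_j)_{j\in S}$, and set $U=G^{-1}(W(g_j))_{j\in S}$. The process $\beta^\perp=\beta-\sum_jU_jh_j$ is uncorrelated with every $W(g_j)$, so it is independent of $U$. The covariance of $U$ is $G^{-1}$. By Hadamard's inequality, its density is at most $(\det G)^{1/2}\le\|g_0\|^{|S|}$.

On $[j,j+1]$ we have $h_j(t)=t-j$, while every other $h_i$ is constant. Given $\beta^\perp$, badness of this interval therefore confines $U_j$ to a set of measure at most $16\kappa L^2$. Integrating the density over the product of these sets proves the lemma. ∎

Let $B^I$ be $B$ minus its affine interpolation between the endpoints of $I$. Put $y_I=|I|^{-H}\sup_I|B^I|$.

**Lemma 6.** There is $c_2=c_2(H,m)$ such that, for every deterministic $S\subset\mathcal D_n$ and $r\ge0$,
$$\mathbb P\Big(\big(\textstyle\sum_{I\in S}y_I^2\big)^{1/2}>c_2(|S|^{1/2}+r)\Big)\le e^{-r^2}.$$

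*Proof.* Rescale to unit intervals. For $I=[j,j+1]$ and $t_j\in I$, we have $B^I_{t_j}=\int B\,d\pi_j$, where $\pi_j$ is a signed measure on $I$ of total variation at most $2$ that annihilates affine functions. For unit vectors $e_j$, the variables $\chi_j=e_j\cdot\int B\,d\pi_j$ satisfy
$$|\mathbb E\chi_i\chi_j|\le\frac12\Big|\iint|s-t|^{2H}\pi_i(ds)\pi_j(dt)\Big|\le C_H(1+|i-j|)^{2H-4}.$$
For $|i-j|\ge2$, this follows from Taylor's formula to second order in each variable. For $|i-j|\le1$ it is immediate.

The bound is summable in $j$. Hence $\operatorname{Var}(\sum_jz_j\chi_j)\le C_H'$ whenever $\sum_j z_j^2\le1$. The variable $(\sum y_I^2)^{1/2}$ is the supremum of these Gaussian sums over all $z_j,e_j,t_j$. Its mean is at most $(|S|\,\mathbb Ey_{[0,1]}^2)^{1/2}$.

The Borell–TIS inequality says that the supremum of a bounded centred Gaussian process with variances at most $C'_H$ exceeds its mean by $r$ with probability at most $e^{-r^2/(2C'_H)}$. The lemma follows. ∎

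### 3.2 Bounds for all trees

A *tree* is a finite sequence of nonempty families $\mathcal T_j\subset\mathcal D_j$, $0\le j\le n$, closed under taking parents. Its size is $M=\sum_j|\mathcal T_j|$. There are at most $2^{LM}$ trees of size $M$: list the vertices in breadth-first order and record the set of children of each.

Set $\eta=1/(16L)$. Fix $\kappa>0$ with $(c_H\kappa L^2)^\eta\le2^{-L-2}$.

**Lemma 7.** There is $C_1=C_1(H,m)$ such that, for each fixed unit vector $v$, almost surely there is $\Gamma_v<\infty$ for which every tree satisfies
$$\#\{I\in\mathcal T_n:I\text{ is }(v,\kappa)\text{-bad}\}\le\eta M+\Gamma_v,\qquad \sum_{I\in\mathcal T_n}y_I^2\le C_1M+\Gamma_v. \tag{3.4}$$

*Proof.* Fix a tree. By Lemma 5 and a union bound over subsets, the probability that $\mathcal T_n$ has at least $\eta M$ bad members is at most $2^M2^{-(L+2)M}$. By Lemma 6 with $r^2=(L+1)M$, the second sum exceeds $C_1M$ with probability at most $e^{-(L+1)M}$, for suitable $C_1$.

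Both bounds remain summable in $M$ after multiplication by $2^{LM}$. By Borel–Cantelli, only finitely many trees are exceptional, and $\Gamma_v$ absorbs them. ∎

### 3.3 Proof of Theorem 4

Put $C_2=1+32L^{1+H}C_1$ and $\zeta=\kappa/(8LC_2)$. Fix a finite $\zeta$-net $\mathcal V$ of the unit sphere. Let $\Omega_0$ be the event that Lemma 7 holds for every $v\in\mathcal V$.

Split $E$ into $|\mathcal V|$ classes according to a net point within $\zeta$ of $v_\tau$. It suffices to prove (3.2) for each nonempty class. So assume that $|v_\tau-v|\le\zeta$ on $E$ for a single $v\in\mathcal V$. Below, $\Gamma$ denotes finite constants depending only on $B,\gamma,C_0$.

Let $\mathcal T_n$ consist of the intervals in $\mathcal D_n$ that meet $E$. Write $M_n=\sum_{j\le n}|\mathcal T_j|$ and $\xi_I=|I|^{-H}\operatorname{osc}_IB$. Define
$$p_n=\varepsilon_n^H|\mathcal T_n|,\qquad o_n=\varepsilon_n^H\sum_{I\in\mathcal T_n}\xi_I,\qquad q_n=\varepsilon_n^H\sum_{I\in\mathcal T_n}\xi_I^2,\qquad P=\sum_{n\le N}p_n.$$
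The left side of (3.2) is $P+\sum_{n\le N}o_n$. Summing a geometric series gives
$$\sum_{n\le N}\varepsilon_n^HM_n\le2P. \tag{3.5}$$

*Step 1: oscillations.* If $I'$ is a child of $I$, then $\operatorname{osc}_{I'}B\le L^{-1}\operatorname{osc}_IB+2|I|^Hy_I$. Therefore
$$\xi_{I'}^2\le2L^{2H-2}\xi_I^2+8L^{2H}y_I^2.$$
Each interval has $L$ children, so (3.4) gives
$$q_{n+1}\le2L^{H-1}q_n+8L^{1+H}\varepsilon_n^H(C_1M_n+\Gamma_v).$$
Sum over $n<N$, using $2L^{H-1}\le1/2$ and (3.5). Since $o_n\le p_n+q_n$, we obtain
$$\sum_{n\le N}o_n\le C_2P+\Gamma. \tag{3.6}$$

*Step 2: branching.* Let $I\in\mathcal T_n$, with $n<N$ and $I\subset[a,T]$. By (3.1), every point of $E\cap I$ is a $d_I$-minimiser of $v\cdot B$ on $I$, where
$$d_I=\mu(I)+C_0|I|^\gamma+\zeta\operatorname{osc}_IB.$$
Suppose that $I$ is not bad and $d_I\le\kappa|I|^H$. Then any two points of $E\cap I$ are less than $|I|/L$ apart, so $I$ has at most two children in $\mathcal T_{n+1}$.

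At most two members of $\mathcal T_n$ are not contained in $[a,T]$. Extending $\mu$ by zero, we conclude that
$$|\mathcal T_{n+1}|\le2|\mathcal T_n|+L(2+\eta M_n+\Gamma_v)+\frac{L}{\kappa\varepsilon_n^H}\sum_{I\in\mathcal T_n}d_I.$$
Multiply by $\varepsilon_{n+1}^H\le\varepsilon_n^H/16$. Each point lies in at most two intervals of $\mathcal D_n$, so
$$p_{n+1}\le\frac{p_n}8+L\varepsilon_n^H(2+\eta M_n+\Gamma_v)+\frac L\kappa\Big(2\|\mu\|+C_0\varepsilon_n^{\gamma-H}p_n+\zeta o_n\Big).$$

Now sum over $n<N$.

- The terms containing $\eta$ contribute at most $P/8$, by (3.5).
- The terms containing $\zeta$ contribute at most $P/8+\Gamma$, by (3.6).
- The terms containing $C_0$ contribute at most $P/8+\Gamma$. Indeed, $\varepsilon_n^{\gamma-H}\to0$, and $p_n\le L^n$ at the finitely many initial levels.

Hence $P\le P/2+2L\kappa^{-1}\|\mu\|N+\Gamma$. Together with (3.6), this proves (3.2). ∎

## 4. Stability

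Assume (A). Let $(X,K)$ and $(Y,\tilde K)$ be $\delta$-solutions on $[a,T]$, and put $Z=X-Y$. For $I=[s,t]$ define
$$k_I=(|K|+|\tilde K|)(s,t],\qquad \rho_I=\operatorname{osc}_IB+|I|^\gamma.$$
The next lemma is a version of the energy inequality of [Ta, Sa]. It does not use (ND).

**Lemma 8.** There are $k_0\in(0,1]$ and $C$ such that, for every partition $\mathcal P$ of $[a,T]$ with all $k_I\le k_0$,
$$|Z_T|^2\le\exp\Big(C\sum_{I\in\mathcal P}(\rho_I+k_I)\Big)\Big(|Z_a|^2+C\sum_{I\in\mathcal P}k_I\big(\delta+|I|^{2\alpha}+|I|^\alpha k_I\big)\Big). \tag{4.1}$$

*Proof.* By iteration it suffices to treat one interval $I=[s,t]$. Write $k=k_I$, $\rho=\rho_I$ and $w=|I|^\alpha$, so that $\rho\le Cw$.

Set $V_u=Z_s+(K-\tilde K)_{su}$ and $\bar V=\sup_I|V|$. By (2.2) and (2.5),
$$\bar e:=\sup_I|Z-V|\le C(\rho\bar V+wk). \tag{4.2}$$
This settles the case $k=0$, so assume $k>0$.

By (2.3) and (2.6),
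$$Z\cdot d(K-\tilde K)\le C(\delta+|Z|^2)\,d(|K|+|\tilde K|).$$
Then (2.7), (4.2) and $\rho\bar V\le C(w^2+\bar V^2)$ give
$$\bar V^2\le|Z_s|^2+Ck\big(\delta+\sup_I|Z|^2+\bar e\big)\le|Z_s|^2+Ck\big(\bar V^2+\delta+w^2+wk\big).$$
For small $k_0$ it follows that
$$\bar V^2\le e^{Ck}\big(|Z_s|^2+Ck(\delta+w^2+wk)\big).$$
Finally, $|Z_t|\le(1+C\rho)\bar V+Cwk$. Square this using $(p+q)^2\le(1+k)(p^2+q^2/k)$. ∎

**Proposition 9.** Work on $\Omega_0$, assume (A) and (ND), and fix $R$. There are $k_1>0$ and $C$, depending also on $R$, such that any two $\delta$-solutions with $|X|,|Y|\le R$ and $k:=k_{[a,T]}\le k_1$ satisfy
$$\sup_{[a,T]}|X-Y|\le C\big(|X_a-Y_a|+\delta^{1/4}\big)^{1/2}. \tag{4.3}$$

*Proof.* Take $k_1\le k_0$. Let $\varepsilon\in(0,1]$ satisfy $\delta\le\varepsilon^\gamma$, and choose $N$ with $\varepsilon_{N+1}<\varepsilon\le\varepsilon_N$. Put
$$E=\{\tau\in[a,T]:X_\tau\in\partial D\text{ or }Y_\tau\in\partial D\},\qquad \mu_0=|K|+|\tilde K|.$$
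The measure $\mu_0$ has mass $k\le1$ and is carried by $E$. If $E$ is empty, (4.3) follows from (2.2) and (2.5). So assume it is not.

*Step 1: contingency at contact times.* Let $I\in\mathcal D_n$, with $n\le N$ and $I\subset[a,T]$. Let $\tau\in E\cap I$, say with $X_\tau\in\partial D$, and choose $\nu\in\mathcal N(X_\tau)$.

By (2.1) and (2.5), $\operatorname{osc}_IX\le C(\mu_0(I)+|I|^\alpha)$. The same estimates, the Lipschitz continuity of $\sigma$, and $\gamma\le2\alpha$ then give, for all $t\in I$ on either side of $\tau$,
$$X_t=X_\tau+\sigma(X_\tau)(B_t-B_\tau)+Q_t,\qquad |Q_t|\le C\big(\mu_0(I)+|I|^\gamma\big).$$
Apply (2.6) with $x=X_\tau$ and $y=X_t$. Since $\delta\le|I|^\gamma$, we obtain
$$\big(\sigma(X_\tau)^\top\nu\big)\cdot(B_t-B_\tau)\ge-C\big(\mu_0(I)+|I|^\gamma\big).$$

By (A), the set $\{(x,\nu):|x|\le R,\ \nu\in\mathcal N(x)\}$ is compact. By (ND), $|\sigma(x)^\top\nu|$ has a positive lower bound on it. After normalising, (3.1) holds with $\mu=C\mu_0$ and a constant $C_0$. Neither constant depends on the two $\delta$-solutions, on $[a,T]$, or on $N$.

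*Step 2: a partition adapted to $E$.* Start from $[0,1]$ and repeatedly subdivide each interval that meets $E$ into its $L$ children, stopping at level $N$. Intersect the final intervals with $[a,T]$ to obtain a partition $\mathcal P$.

Each final interval either has level $N$ and meets $E$, or misses $E$ and has a parent that meets $E$. Theorem 4 therefore gives
$$\sum_{I\in\mathcal P}\rho_I\le L(C\Lambda kN+\Gamma).$$
Moreover, $k_I=0$ unless $|I|\le\varepsilon_N$. The last sum in (4.1) is thus at most $C\varepsilon^\alpha$. Since $N\log L\le\log(1/\varepsilon)$, we get
$$|Z_T|^2\le C\varepsilon^{-\lambda k}\big(|Z_a|^2+\varepsilon^\alpha\big), \tag{4.4}$$
where $C$ and $\lambda$ do not depend on $\varepsilon$, $\delta$, $k$ or $[a,T]$. The same bound holds at every earlier time, by restriction.

*Step 3: choice of scale.* Decrease $k_1$ so that $\lambda k_1\le\alpha/2$. Put $z=|Z_a|^2+\delta^{1/2}$.

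If $0<z\le1$, choose $\varepsilon^\alpha=z$. This is allowed because $\delta\le\varepsilon^{2\alpha}\le\varepsilon^\gamma$. Then (4.4) gives $\sup|Z|^2\le Cz^{1/2}$, which implies (4.3). If $z=0$, let $\varepsilon\to0$ in (4.4). If $z>1$, use $|Z|\le2R$. ∎

## 5. Existence and proof of Theorem 1

The next lemma holds for every weakly geometric $\alpha$-Hölder driver. Its first part follows the classical argument of [Ta, Sa].

**Lemma 10.** Assume (A) and (B).

(a) For all sufficiently small $\delta$, every $\delta$-solution satisfies
$$|X_{st}|+|K|(s,t]\le C\big((t-s)^\alpha+\delta\big).$$
The constants are uniform over bounded sets of rough paths.

(b) Let $(X^j,K^j)$ be $\delta_j$-solutions driven by $\mathbf B^j$ and started from $(a,x)$. If $\delta_j\to0$ and $\mathbf B^j\to\mathbf B$, then a subsequence converges uniformly to a solution driven by $\mathbf B$.

*Proof.* (a) By subdivision, it suffices to treat small $w=(t-s)^\alpha+\delta$. Fix a small $r<r_1/4$, and assume $w\le r$. Let $\tau$ be the first time in $[s,t]$ at which $|X_{s\tau}|\ge r$, or $t$ if there is none. Put
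$$O=\sup_{u\in[s,\tau]}|X_{su}|\le2r,\qquad k=|K|(s,\tau].$$
By (2.1) and (2.5), $|X_{su}-K_{su}|\le Cw(1+k)$ on $[s,\tau]$.

All boundary points visited during $[s,\tau]$ are within $4r$ of each other. Condition (B) gives
$$c_1k\le|K_{s\tau}|\le O+Cw(1+k).$$
For small $r$ and $w$ it follows that $k\le C(O+w)\le1$, and so $|X_{su}-K_{su}|\le Cw$. By (2.7) and (2.6) with $y=X_s$,
$$|K_{su}|^2\le2\int_{(s,u]}K_{sv}\cdot dK_v\le Ck(O^2+w).$$
Therefore $O^2\le Cw^2+C(O+w)(O^2+w)$. For small $r$ and $w$ this gives $O\le Cw$. If also $Cw<r$, then $\tau=t$, which proves (a).

(b) By (a), the functions $X^j$, $K^j$ and $|K^j|(a,\cdot\,]$ are bounded and asymptotically equicontinuous. Along a subsequence they converge uniformly to continuous functions $X$, $K$ and $\ell$. The path $X$ stays in $D$, and $dK=f\,d\ell$ with $|f|\le1$. Inequality (2.5) passes to the limit with $\ell_{st}$ in place of $|K|(s,t]$, and this gives (2.4).

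For each $y\in D$ we have the inequality of measures
$$(y-X^j)\cdot dK^j\ge-(2r_0)^{-1}|y-X^j|^2\,d|K^j|.$$
Pass to the weak limit for $y$ in a countable dense subset of $D$. For $d\ell$-a.e. $t$ we obtain
$$f_t\cdot(y-X_t)\ge-(2r_0)^{-1}|y-X_t|^2\qquad\text{for all }y\in D.$$
Where $f_t\neq0$, this says that $f_t/|f_t|\in\mathcal N(X_t)$, with exterior radius $r_0|f_t|$. Hence (2.3) holds. ∎

**Proof of Theorem 1.** Two solutions from the same point are bounded, and their variation measures are finite and have no atoms. Cut $[a,1]$ into finitely many intervals with $k_I\le k_1$. Proposition 9 with $\delta=0$, applied successively, proves part 1.

Now assume (B). Lemma 10(b), applied to the projection scheme, gives existence. By Lemma 10(a), for small $\delta$ all $\delta$-solutions started in a given ball stay in a fixed larger ball. For any two of them, $[a,1]$ can be cut into a fixed number $J$ of intervals with $k_I\le k_1$. Iterating (4.3) gives
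$$\|X-Y\|_\infty\le C\big(|X_a-Y_a|+\delta^{1/4}\big)^{2^{-J}}.$$
Taking $\delta=0$ and $\delta=Ch^\alpha$ proves the two estimates in part 2. If the lift is adapted, so are the scheme and its limit.

Part 3 follows from Lemma 10(b) and uniqueness. ∎

## 6. Brownian motion: proof of Theorem 2

Existence follows from Lemma 10. For uniqueness we combine Lemma 8 with a telescoping argument. The latter is the one Shaposhnikov [Sh] used to reprove Davie's path-by-path uniqueness theorem [Da]. Take $\alpha=0.49$.

*Step 1: a superlinear local estimate.* Let $X,Y$ be solutions on an interval $[s,t]$ of length at most $h$, with $h$ small. Cut it into at most $2h/\varepsilon$ pieces of length at most $\varepsilon=h^{1/(1-\alpha)}$. Then $\sum\rho_I\le Ch\varepsilon^{\alpha-1}=C$.

Lemma 10(a) gives $k_I\le C\varepsilon^\alpha$ and $\sum k_I\le Ch^\alpha$. So Lemma 8 yields $|Z_t|^2\le C(|Z_s|^2+h^\alpha\varepsilon^{2\alpha})$. Since $\alpha+2\alpha/(1-\alpha)>12/5$,
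$$|X_t-Y_t|\le C\big(|X_s-Y_s|+h^{6/5}\big). \tag{6.1}$$

*Step 2: the adapted solutions.* Under (A) and (B), the reflected Stratonovich equation has a unique strong solution $U_t=\Phi_{st}(x)$ for each $(s,x)$ [Sa]. We check that it is almost surely a solution in our sense.

The flow $\varphi$ coincides almost surely with the Stratonovich flow [FV, Chapter 17]. By the Itô–Wentzell formula [Ku], the process $\Psi_t=\varphi_{st}^{-1}(U_t)$ satisfies $d\Psi_t=D\varphi_{st}(\Psi_t)^{-1}dK_t$. Hence, uniformly as $v-u\to0$,
$$U_v-\varphi_{uv}(U_u)=\varphi_{sv}(\Psi_v)-\varphi_{sv}(\Psi_u)=K_{uv}+o(1)|K|(u,v].$$
This gives (2.4).

For two adapted solutions $U,V$ on $[s,1]$, put $S_t=\exp(-k_{[s,t]}/r_0)|U_t-V_t|^2$. By (A), the reflection terms in Itô's formula for $S$ are nonpositive. The coefficients are Lipschitz, so for each $p\ge2$ there is a deterministic $c_p$ for which $e^{-c_pt}S_t^p$ is a nonnegative local supermartingale. The maximal inequality, conditioned on the past at time $s$, gives
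$$\mathbb P\Big(\sup_{t\ge s}S_t>A^2S_s\Big)\le e^{c_p}A^{-2p},\qquad A>0. \tag{6.2}$$

*Step 3: telescoping.* Let $h=2^{-n}$ and $t_j=jh$. Choose an $h^2$-net $\mathcal G_n$ of $D\cap\{|x|\le n\}$ with $O(h^{-3d})$ points.

Apply (6.2) with $A=h^{-1/10}$ and $p$ large, and then Borel–Cantelli. Lemma 10(a) bounds the exponential weights uniformly. Almost surely, for all large $n$, all $j$, all $x,y\in\mathcal G_n$ and all $t\ge t_{j+1}$,
$$|\Phi_{t_jt}(x)-\Phi_{t_{j+1}t}(y)|\le Ch^{-1/10}|\Phi_{t_jt_{j+1}}(x)-y|. \tag{6.3}$$
Only countably many adapted solutions occur here, so all of them are solutions in our sense outside a single null set.

Fix such a sample path. Let $X,Y$ be any two solutions with $X_a=Y_a$, and let $t_i$ be the first grid time at or after $a$. For large $n$ choose $x_j\in\mathcal G_n$ within $h^2$ of $X_{t_j}$, for $j\ge i$. Choose $y_j$ in the same way for $Y$ when $j>i$, and put $y_i=x_i$. By (6.1), $|y_i-Y_{t_i}|\le Ch^{6/5}$.

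Applying (6.1) again gives $|\Phi_{t_jt_{j+1}}(x_j)-x_{j+1}|\le Ch^{6/5}$, and likewise for the $y_j$. Fix a dyadic $t>a$ and sum (6.3) over the at most $h^{-1}$ steps before $t$. Both $X_t$ and $Y_t$ are then within $Ch^{1/10}$ of $\Phi_{t_it}(x_i)$. Letting $n\to\infty$ gives $X_t=Y_t$. By continuity, $X=Y$. ∎

## 7. A counterexample: proof of Theorem 3

Let $D=\{x\in\mathbb R^3:x_3\ge\sqrt{3(x_1^2+x_2^2)}\}$. This cone satisfies (A) and (B). We construct a matrix path $M$ and a vector path $u$ such that
$$dX=(dM)X+du+dK,\qquad X_0=0, \tag{7.1}$$
has two solutions. Both spiral out of the vertex along the boundary. Reflection turns their difference, so that an oscillating $M$ can keep stretching it.

*Geometry.* Define
$$p(s)=\tfrac12(\cos s,\sin s,\sqrt3),\quad q(s)=(-\sin s,\cos s,0),\quad \nu(s)=\tfrac12(-\sqrt3\cos s,-\sqrt3\sin s,1).$$
This is an orthonormal frame, $p(s)\in\partial D$, and $\nu(s)$ is the inward normal at $p(s)$. We have $p'=q/2$ and $q'=-p/2+\sqrt3\nu/2$. The $4\pi$-periodic unit tangent field $\theta=\cos(s/2)p-\sin(s/2)q$ therefore satisfies
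$$\theta'=g\nu,\qquad g(s)=-\tfrac{\sqrt3}2\sin(s/2).$$

Let $P=\mathrm{Id}-\theta\theta^\top$. Its mean $\bar P$ over a period is positive definite, because the line spanned by $\theta$ is not constant. The periodic matrix $A=\mathrm{Id}-\bar P^{-1}P$ has mean zero and satisfies $A\theta=\theta$.

*The two paths.* Let $\Pi$ be the nearest-point projection onto $\partial D$, which is smooth near the circle traced by $p$. For $s\le-s_0$, with $s_0$ large, put
$$X=s^{-2}p,\qquad Y=s^{-2}\,\Pi(p+s^{-2}\theta),\qquad Z=Y-X.$$
Both $X$ and $Y$ lie on $\partial D$. Since $\theta$ is tangent, $\Pi(p+r\theta)=p+r\theta+r^2f(s,r)$, with $f$ smooth and periodic in $s$. Hence
$$Z=s^{-4}\theta+O(s^{-6})\ne0,\qquad Z'=4|s|^{-5}\theta+s^{-4}g\nu+O(s^{-6}).$$

The inward normal at $Y$ is $\tilde\nu=\nu+O(s^{-2})$. Define
$$K'=s^{-4}\nu,\qquad \tilde K'=s^{-4}(1+g)\tilde\nu.$$
These are integrable positive multiples of the inward normals. Using $A\theta=\theta$, we find
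$$e:=Z'-\tilde K'+K'-4|s|^{-1}AZ=O(s^{-6}).$$

*The driver.* Set
$$M'=4|s|^{-1}A+\frac{eZ^\top}{|Z|^2}=4|s|^{-1}A+O(s^{-2}),\qquad u'=X'-M'X-K'=O(s^{-2}).$$
By construction,
$$X'=M'X+u'+K',\qquad Y'=M'Y+u'+\tilde K'. \tag{7.2}$$
Define $M,u,K,\tilde K$ by integrating from $-\infty$. Because $A$ has a bounded primitive, integration by parts shows that the integral defining $M$ converges and is $O(|s|^{-1})$. Thus each $F\in\{M,u,X,Y,K,\tilde K\}$ satisfies $|F|+|F'|\le C/|s|$.

*Regularity.* Change time by $s=-s_0e^{1/t}$, $0<t\le1$, and put $F=0$ at $t=0$. Then $|F_t|\le Ce^{-1/t}$ and $|dF/dt|\le Ct^{-2}$.

Let $t_1<t_2$. If $t_1\le t_2/2$, then $|F_{t_1t_2}|\le Ce^{-1/t_2}\le C(t_2-t_1)$. Otherwise,
$$|F_{t_1t_2}|\le C\min\big(e^{-1/t_2},\,(t_2-t_1)t_2^{-2}\big)\le C_\alpha(t_2-t_1)^\alpha\qquad\text{for every }\alpha<1.$$
So all six paths are Hölder continuous of every order below one.

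Integrate (7.2) over $[t_1,t]$ and let $t_1\to0$. This shows that $(X,K)$ and $(Y,\tilde K)$ both solve (7.1) in the Young sense. They differ at every positive time.

Finally, the coefficient $\sigma(x)(M,u)=Mx+u$ satisfies $\sigma\sigma^\top\ge\mathrm{Id}$. Cutting off the term $Mx$ outside a large ball makes it $C_b^\infty$ and preserves both ellipticity and the two solutions. ∎
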